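# Dynamical localization for interacting kicked rotors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $d$ quantum particles on a circle, driven by periodic kicks:
$$i\dot u=-\Delta u+W(x)u+\sum_{k\in\mathbb Z}\delta(t-2\pi\tau k)\,V(x)u,\qquad x\in\mathbb T^d,$$
with $W$ and $V$ real analytic. If $W$ and $V$ are sums of functions of one variable, the particles are independent kicked rotors. The problem of many-body dynamical localization asks whether their localization survives an interaction. With the period as the only parameter, we prove the following for every $d$.

*If the interaction is weak and the kicks have any size, or if the kicks are weak and the interaction has any size, then for most $\tau$ the Floquet operator has pure point spectrum and all Sobolev norms stay bounded for all time.*

## 1. Introduction

We study the periodically kicked Schrödinger equation
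$$i\dot u=-\Delta u+W(x)u+\sum_{k\in\mathbb Z}\delta(t-2\pi\tau k)\,V(x)u$$
on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. Here $\tau>0$, and $W,V$ belong to the space $\mathcal A_\rho$, $\rho>0$, of real functions with
$$\|f\|_\rho=\sum_{l\in\mathbb Z^d}|\hat f(l)|e^{\rho|l|}<\infty .$$
The standard example is a system of $d$ identical rotors with a pair interaction,
$$W=g\sum_{i<j}w(x_i-x_j),\qquad V=\kappa\sum_j\cos x_j. \tag{1.1}$$

*The Floquet operator.* Put $\mathbf e(s)=e^{-2\pi is}$ and $H=-\Delta+W$. The evolution over one period is
$$U=U(\tau;W,V)=\mathbf e(\tau H)\,e^{-iV}.$$
We regard $U$ as a unitary matrix on $\ell^2(\mathbb Z^d)$, in the Fourier basis $(e_n)$.

We call $U$ *slow* if there are $C,a>0$ such that
$$|U^t(m,n)|\le C(1+|t|)\,e^{-|m-n|^a}\qquad\forall\, t\in\mathbb Z,\ m,n\in\mathbb Z^d .$$
In time $t$ the momentum then moves by at most a power of $\log t$, wherever it starts.

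We call $U$ *localized* if

- it has an orthonormal basis of eigenfunctions, each satisfying $\hat\psi(m)=O(e^{-|m|^c})$ for some $c>0$, and
- $\sup_{t\in\mathbb Z}\|U^t\|_{H^s\to H^s}<\infty$ for every $s\ge0$.

Let $\mathcal D_d$ be the set of $\tau>0$ for which there are $\gamma,\sigma>0$ with
$$|P(\tau)|\ge\gamma|P|^{-\sigma} \tag{1.2}$$
for all non-zero integer polynomials $P$ of degree at most $d$. Here $|P|$ is the largest modulus of a coefficient. This set has full measure. It contains the positive algebraic numbers of degree greater than $d$. By Mahler's transcendence measure for $\pi$ [Ma], it also contains every $\tau$ for which the period $2\pi\tau$ is rational.

**Theorem A.** *Let $d\ge1$ and $W_0,V_0\in\mathcal A_\rho$. Assume that either*

*(a) $W_0=\sum_jw_j(x_j)$ and $V_0=\sum_jv_j(x_j)$, or*

*(b) $V_0=0$.*

*Then for each $\tau\in\mathcal D_d$ there is $\varepsilon(\tau)>0$ such that $U(\tau;W,V)$ is slow whenever*
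$$\varepsilon:=\|W-W_0\|_\rho+\|V-V_0\|_\rho<\varepsilon(\tau).$$
*For fixed $W$ and $V$, the operator is localized for all these $\tau$ outside a set of Hausdorff dimension zero. In any bounded interval, the outer measure of the set of $\tau$ for which it is not localized tends to zero with $\varepsilon$.*

There is no smallness condition on $W_0$ or $V_0$. For the model (1.1), the theorem applies at every $\kappa$ if $g$ is small, and at every $g$ if $\kappa$ is small. In both regimes the kinetic energy is bounded for all time, for most periods. By restriction to symmetric or antisymmetric functions, the same holds for bosons and fermions. The interaction may act between the kicks, during the kicks, or both.

The threshold $\varepsilon(\tau)$ depends on $d$, and contact interactions are not covered. Nor do we treat kicks and interactions that are both strong. For $d\ge3$ rotors strongly coupled through the kicks, one expects delocalization [N+].

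*Stability.* We deduce Theorem A from a statement about arbitrary $W$ and $V$.

**Theorem B.**

*(i) For every $\tau\in\mathcal D_d$, the set of $(W,V)$ for which $U(\tau;W,V)$ is slow is open in $\mathcal A_\rho\times\mathcal A_\rho$.*

*(ii) For every $(W,V)$, the set of $\tau$ for which $U(\tau;W,V)$ is slow but not localized has Hausdorff dimension zero.*

*Chains of resonances.* For a time-independent Hamiltonian, the resonant momenta lie near a sphere and split into well separated clusters. Kicks conserve the energy only modulo $1/\tau$, so resonant momenta occur throughout the lattice. In dimension one it is enough to know that they are rare. For $d\ge2$ a rare set may contain long chains, and the main task is to exclude these.

Suppose there is a long resonant chain. On a piece of it, $W$ can be replaced by its average along the directions of the chain. The matrix near $n$ then depends only on $\tau|n|^2$ and $2\tau n$ modulo one. Comparing two points of the chain eliminates the first quantity and confines the second to a thin semi-algebraic set. Finally, a Sard-type argument and (1.2) force a long piece of the chain to follow a lattice of lower rank. This descent cannot go on for ever.

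*Some references.* The quantum kicked rotor was introduced in [CCFI] and related to Anderson localization in [FGP]. For one rotor, Bourgain [Bo02] proved localization for weak kicks and most parameters; see also [SY]. Shi and Wen [SW] have recently treated the one-rotor model at all couplings. We claim nothing new for localization of a single rotor. We do need a one-particle bound that is uniform in the initial momentum and allows a static potential, and we prove it in Section 7.

The effect of interactions has been debated in the physics literature, with arguments for the loss of localization [QAPF] and for its persistence [RRGK]. Persistence was observed experimentally in [G+]. These three works concern contact interactions. We know of no published proof of localization for interacting kicked rotors with quadratic kinetic energy. The closest many-particle theorems concern time-independent deterministic models: two quasi-periodic particles at large disorder [BK], and particles in a linear potential [DHLV].

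We use several known techniques. The multi-scale method is due to Fröhlich and Spencer [FS]. Its combination with semi-algebraic sets and chains of singular sites is described by Bourgain in [Bo05]. Germinet and Klein [GK] started a multi-scale analysis from a transport bound. Töplitz limits along lattice directions, and induction on the number of such directions, come from Eliasson and Kuksin [EK]. Section 7 applies Herman's subharmonicity argument [He] to minors, and estimates a Green function by Cramer's rule in the manner of [BJ].

*Description of the paper.* There are three parts. Part I (Sections 2 and 3) shows that resonant sites form no long chains. Part II (Sections 4 and 5) proves Theorem B. Part III (Sections 6 to 8) shows that the unperturbed systems are slow and concludes the proof of Theorem A. Three elementary lemmas are collected in the appendix.

*Notations.* $B(n,L)$ is the closed Euclidean ball in the lattice. $\|\cdot\|$ is the $\ell^2$ norm or the operator norm, and $\|\cdot\|_{HS}$ is the Hilbert–Schmidt norm. Scalar products are linear in the first argument. For a matrix $A$ we put
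$$\|A\|_\rho=\sum_le^{\rho|l|}\sup_{m-n=l}|A(m,n)|.$$
This is an algebra norm which dominates $\|A\|$ and extends the norm of $\mathcal A_\rho$.

Throughout, $C_0$ is a bound for $\|W\|_\rho+\|V\|_\rho$. Constants $C,c>0$ may depend on $d,\tau,\rho,C_0$. In Sections 5 and 7 they may depend on $W$ and $V$ themselves.

## PART I. THE RESONANT SITES

This part contains the arithmetic of the proof. Its result is Proposition 3.1.

## 2. Chains and semi-algebraic sets

### 2.1. Orders of magnitude

We shall argue by contradiction along a sequence. In this section all objects, except $\tau$ and the dimensions, depend on an index $q\to\infty$, and $L=L_q\to\infty$. We pass to subsequences freely. A quantity is

- *moderate* if it is $O(L^p)$ for some fixed $p$;
- *huge* if, for every $p$, it eventually exceeds $L^p$;
- *negligible* if it is $O(L^{-p})$ for every $p$.

For families of quantities, these bounds are understood to be uniform.

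A semi-algebraic set has *degree* at most $D$ if it is described by sign conditions on at most $D$ polynomials of degree at most $D$. The degree of a function is that of its graph. In a fixed number of variables, quantifier elimination and cylindrical decomposition have polynomial complexity [BPR, Chapters 11 and 14]. So these operations preserve moderate degree, and a set of moderate degree has moderately many components.

### 2.2. Chains

A *long chain* in $\mathbb Z^r$ is a finite sequence of points with moderate steps and huge diameter. A *piece* is a run of consecutive points. If $m_*$ belongs to a long chain and $N$ is huge, then the maximal piece through $m_*$ contained in $B(m_*,N)$ is long.

A lattice is *moderate* if it has a basis of moderate integer vectors. A long chain in $\mathbb Z^r$ is *flat* if, along a subsequence, it has a long piece within moderate distance of a coset of a moderate lattice of rank less than $r$.

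**Lemma 2.1.** *A long chain covered by moderately many cosets of a proper subspace $F\subset\mathbb R^r$ is flat.*

*Proof.* Let the chain be $m_0,m_1,\dots$. We write each coset that it meets as $m_0+b+F$. For the first coset take $b=0$. When a step enters a new coset, add that step to the vector of the coset just left. All these integer vectors are moderate.

Let $b_i$ be the vector of the coset containing $m_i$. The vectors $b_i+(m_{i+1}-m_i)-b_{i+1}$ are moderate integer vectors in $F$. Their span $F_0$ contains $m_i-m_0-b_i$ for all $i$. A basis of $F_0$ chosen among them generates a moderate lattice, and every point of $F_0$ is within moderate distance of this lattice. ∎

### 2.3. Thin sets

**Proposition 2.2.** *Let $\tau\in\mathcal D_r$ and $0\le s\le r$. Let $S\subset[0,1]^s$ be semi-algebraic, of moderate degree and negligible measure. If every point $m$ of a long chain in $\mathbb Z^r$ satisfies*
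$$y(m):=(\{2\tau m_1\},\dots,\{2\tau m_s\})\in S,$$
*then the chain is flat. Here $m_1,\dots,m_s$ are the first $s$ coordinates of $m$, and $\{\cdot\}$ is the fractional part.*

*Proof.* We use induction on $s$. For $s=0$ the cube is a point of measure one, so $S$ is empty and there is nothing to prove. Let $s\ge1$ and write $y=(x,y_s)$. Choose a negligible $\epsilon>0$ with $\operatorname{Leb}S\le\epsilon^2$.

*1. Reduction to graphs.* The set of $x$ whose fibre in $S$ contains an interval of length $\epsilon$ has measure at most $\epsilon$. By cylindrical decomposition, we can enlarge it by a null set to a set $S_0$ of moderate degree with the following property. There are moderately many $C^1$ functions $f_j$ of moderate degree, defined on open subsets of $[0,1]^{s-1}$, such that
$$(x,y_s)\in S,\ x\notin S_0\quad\Longrightarrow\quad |y_s-f_j(x)|\le\epsilon\ \text{ for some }j. \tag{2.1}$$

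*2. Transversal intersections.* For $N\ge1$, consider the vectors $u=(u',u_s)\in[-1,1]^s$ of the form $2\tau h-k$ with $h,k\in\mathbb Z^s$ and $|h|\le N$. Let $S_N\subset[0,1]^{s-1}$ consist of those $x$ for which, for one of these $u$, either $x+u'\in S_0$, or one of the functions
$$g(x)=f_{j'}(x+u')-f_j(x)-u_s$$
is defined at $x$ and satisfies $|g(x)|\le2\epsilon$ and $|\nabla g(x)|\ge\sqrt\epsilon$. Taking $u=0$ shows that $S_0\subset S_N$.

If $N$ is moderate, then $S_N$ has moderate degree, and it has negligible measure by Lemma A.3(i). Suppose that, for some fixed $p$ and infinitely many $q$, every point of the chain satisfies $x(m)\in S_{L^p}$. Then the induction hypothesis finishes the proof.

Otherwise there are a huge $N$ and a point $m_*$ of the chain with $x(m_*)\notin S_N$. Since $S_N$ increases with $N$, we may replace $N$ by any smaller huge quantity. We keep only the maximal piece through $m_*$ in $B(m_*,N)$.

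*3. Parallel tangent planes.* Choose $j$ as in (2.1) for $y(m_*)$, and put $\nu=\nabla f_j(x(m_*))$. For a point $m$ of the piece, choose $j'$ as in (2.1) for $y(m)$. With $u=y(m)-y(m_*)$ we have $|g(x(m_*))|\le2\epsilon$. Since $x(m_*)\notin S_N$, it follows that
$$|\nabla f_{j'}(x(m))-\nu|<\sqrt\epsilon .$$
Apply Lemma A.3(ii) to the functions $f_{j'}(x)-\nu\cdot x$. It divides the piece into moderately many classes, on each of which $y_s(m)-\nu\cdot x(m)$ varies by at most a negligible $\epsilon'$. The number $\epsilon'$ does not depend on $N$.

*4. The Diophantine condition.* Let $m,m'$ be in the same class, and let $h$ consist of the first $s$ coordinates of $m-m'$. The vector $y(m)-y(m')=2\tau h-k$ is bounded, and it lies within $\epsilon'$ of the hyperplane $u_s=\nu\cdot u'$. So any $s$ vectors of this kind, from any classes, satisfy
$$|\det(2\tau h_1-k_1,\dots,2\tau h_s-k_s)|\le C\epsilon'.$$
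This determinant is $P(\tau)$ for an integer polynomial $P$ of degree at most $s$ with $|P|\le CN^s$. The coefficient of degree $s$ is $2^s\det(h_1,\dots,h_s)$.

Choose the huge quantity $N$ so that $\epsilon'N^{s\sigma}\to0$. Then (1.2) forces $P=0$. Hence the vectors $h$ do not span $\mathbb R^s$, and all the differences $m-m'$ lie in one proper subspace of $\mathbb R^r$. Lemma 2.1 applies. ∎

## 3. Separation of resonances

### 3.1. Truncations

For $\Lambda\subset\mathbb Z^d$, let $H_\Lambda$ and $V_\Lambda$ be the restrictions of the matrices $H$ and $V$ to $\Lambda\times\Lambda$. Put
$$U_\Lambda=\mathbf e(\tau H_\Lambda)e^{-iV_\Lambda}.$$
This matrix is unitary on $\ell^2(\Lambda)$. We extend it and its inverse by zero.

The Dyson series writes the entries of $U_\Lambda^{\pm1}$ as sums over paths in $\Lambda$. These sums are dominated, term by term, by those for $\exp(2\pi\tau|W|+|V|)$, where the absolute values are taken entrywise. Only paths leaving $\Lambda$ contribute to $U-U_\Lambda$. Therefore
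$$\|U_\Lambda^{\pm1}\|_\rho\le C,\qquad \|(U^{\pm1}-U_\Lambda^{\pm1})u\|\le Ce^{-\rho\operatorname{dist}(\operatorname{supp}u,\Lambda^c)}\|u\|. \tag{3.1}$$

### 3.2. The separation estimate

A site $n$ is *$(L,\delta)$-resonant* for a matrix $A$ if there is $w\ne0$, supported in $B(n,L)$, with $\|Aw\|\le\delta\|w\|$.

A set $\Sigma\subset\mathbb Z^d$ is *$(L,q)$-separated* if every sequence in $\Sigma$ with steps at most $L^3$ has diameter at most $L^q$.

**Proposition 3.1.** *Let $\tau\in\mathcal D_d$. There is an integer $q=q(d,\tau,\rho,C_0)\ge3$ such that, for all $L\ge q$ and all $z\in\mathbb C$, the set of $(L,L^{-q})$-resonant sites for $U-z$ is $(L,q)$-separated.*

*Proof.* If not, then for each $q$ there is a counterexample $L_q,z_q,W_q,V_q$. We use the language of Section 2.

Call a chain *resonant* if all its points are $(R,\delta)$-resonant for some moderate $R$ and negligible $\delta$. We may always assume $R\ge L$ and $\delta\ge e^{-L}$. By assumption there is a long resonant chain. If we move each of its points by a moderate distance, it remains long and resonant.

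*1. The Töplitz limit.* For $K\ge1$ put
$$E_K(n)=\operatorname{span}\{l\in\mathbb Z^d:\ |l|\le K,\ |l\cdot n|\le K\},$$
and let $j(K)$ be the minimum of $\dim E_K(n)$ over the chain. After a diagonal extraction, $j(L^p)$ is eventually independent of $q$ for each integer $p$. These eventual values are non-decreasing in $p$ and bounded by $d$, so they stabilize. Hence there are a moderate $K$ and a huge $N$ with $j(K)=j(N^3)$.

Choose a point $n_*$ of the chain such that $E:=E_{N^3}(n_*)$ has this dimension. Then
$$E_N(n)\subset E\qquad\forall\, n\in B(n_*,N). \tag{3.2}$$
For points of the chain in this ball, comparison of dimensions gives $E_K(n)=E$. By Cramer's rule, the orthogonal projection of such an $n$ on $E$ is moderate, and $E^\perp$ is spanned by a moderate lattice. Take the maximal piece through $n_*$ in $B(n_*,N/2)$ and move it into that lattice. This gives a long resonant chain in $B(n_*,N)$.

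Let $W_E$ be the part of $W$ with Fourier modes in $E$. Let $n$ be a point of the new chain and put $Q=B(0,2R)$. If $k,k'\in n+Q$ and $l=k-k'\notin E$, then (3.2) gives
$$\big||k|^2-|k'|^2\big|\ge2|l\cdot n|-CR^2\ge N.$$
For such pairs put $S(k,k')=\hat W(l)/(|k|^2-|k'|^2)$, and put $S(k,k')=0$ otherwise. Then $\|S\|\le C/N$, and $[-\Delta,S]=W-W_E$ on $n+Q$. By Lemma A.1, replacing $W$ by $W_E$ changes $U_{n+Q}$ by $O(1/N)$. By (3.1), the chain is therefore resonant for $U(\tau;W_E,V)-z$.

From now on we replace $W$ by $W_E$.

*2. A lattice of minimal rank.* Let $r$ be the smallest integer such that, along some subsequence, a coset $n_0+\Gamma$ of a moderate lattice $\Gamma\subset E^\perp$ of rank $r$ contains a long resonant chain. Step 1 shows that $r$ exists, and clearly $r\ge1$.

Write $\Gamma=P\mathbb Z^r$ with a moderate integer matrix $P$, and put $G={}^t\!PP$. Since $\det G\ge1$, the matrix $G^{-1}$ is moderate. Write the points of the chain as $n=n_0+Pm$. The points $m$ then form a long chain in $\mathbb Z^r$.

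This chain is not flat. Otherwise we could move a long piece of the resonant chain into a coset of a moderate sublattice of $\Gamma$ of smaller rank.

Again put $Q=B(0,2R)$, with the $R$ of the present chain, and identify $n+Q$ with $Q$. The diagonal matrices with entries $({}^t\!Pk)_i$, $k\in Q$, commute with $W_Q$, because ${}^t\!P$ vanishes on $E$. Hence
$$U_{n+Q}=\mathbf e(\tau|n|^2)\,Y(2\tau m),\qquad Y(y)=\operatorname{diag}\big(\mathbf e(y\cdot{}^t\!Pk)\big)\,Y_0,$$
where the unitary matrix $Y_0$ does not depend on $m$. In the same way, for $h\in\mathbb Z^r$,
$$U_{n+Ph+Q}=\mathbf e(\tau|n|^2)\,Y^h(2\tau m),\qquad Y^h(y)=\mathbf e(y\cdot Gh+c_h)\,Y(y+2\tau h),$$
with $c_h=\tau(2n_0\cdot Ph+|Ph|^2)$. Both $Y$ and $Y^h$ are $\mathbb Z^r$-periodic.

*3. Elimination of $z$.* By (3.1), there is a negligible $\delta\ge e^{-L}$ such that $z$ is within $\delta$ of $\operatorname{spec}U_{n+Q}$ for all $n$ in the chain. Put
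$$\phi_h(y)=\operatorname{dist}\big(\operatorname{spec}Y(y),\operatorname{spec}Y^h(y)\big).$$
If $m$ and $m+h$ both belong to the chain, then $\phi_h(2\tau m)\le2\delta$.

Let $b=\max_{k\in Q}|{}^t\!Pk|$. Starting at any point $m$, follow the chain towards a distant point. Stop at the first point $m+h$ such that
$$|(Gh)_i|\ge2b+1\quad\text{for some }i. \tag{3.3}$$
The vectors $h$ obtained in this way are uniformly moderate. For each of them, (3.3) allows us to apply Lemma A.2 in the variable $y_i$. So, for any negligible $\delta'$, the set $\{y\in[0,1]^r:\phi_h(y)\le\delta'\}$ has negligible measure.

*4. Conclusion.* The number $\phi_h(y)$ is the smallest singular value of the normal matrix $Y(y)\otimes1-1\otimes Y^h(y)$. This matrix is a trigonometric polynomial with moderate frequencies. It therefore has a Taylor polynomial $Z_h(y)$ of moderate degree which approximates it within $\delta$ on $[0,1]^r$. Put
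$$S_h=\{y\in[0,1]^r:\ |\det Z_h(y)|^2\le9\delta^2\|\operatorname{adj}Z_h(y)\|_{HS}^2\}.$$
This set has moderate degree, and
$$\{\phi_h\le2\delta\}\subset S_h\subset\{\phi_h\le4\delta\,\#Q\}.$$
The union of the sets $S_h$, over the vectors $h$ of Step 3, has moderate degree and negligible measure. It contains the fractional part of $2\tau m$ for every $m$ in the chain. By Proposition 2.2 the chain is flat, which contradicts Step 2. ∎

## PART II. STABILITY

Here we prove Theorem B. Section 4 works with a fixed $\tau$. Periods are discarded only in Section 5.

## 4. The multi-scale induction

### 4.1. Regular sites

Let $A$ be a matrix with $|A(m,n)|\le Ce^{-\rho|m-n|}$ for $m\ne n$. For a bounded sequence $u$ put
$$M_Lu(n)=\sup_me^{-|m-n|/L}|u(m)|.$$
A site $n$ is *$L$-regular* for $A$ if every bounded $u$ with $Au=0$ on $B(n,L)$ satisfies
$$|u(n)|\le\tfrac12M_Lu(n). \tag{4.1}$$
An $L$-regular site is $L'$-regular for all $L'\ge L$.

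If a bounded $u$ satisfies (4.1) at all points of a set $\Omega$, then for every $n$
$$|u(n)|\le\sup_{m\notin\Omega}e^{-|m-n|/L}|u(m)|. \tag{4.2}$$
Indeed, by the triangle inequality, the points $m\in\Omega$ contribute at most $\frac12M_Lu(n)$ to the supremum defining $M_Lu(n)$.

### 4.2. The inductive step

**Lemma 4.1.** *Let $q\ge3$, let $L$ be large in terms of $q$, and put $L'=L^{q+1}$. Assume that the set $\Sigma$ of sites which are not $L$-regular is $(L,q)$-separated. Then every site is $L'$-regular or $(L',e^{-L})$-resonant.*

*If moreover $A$ is invertible and $\|A^{-1}\|<e^L$, then*
$$|A^{-1}(m,n)|\le\|A^{-1}\|\,e^{1-|m-n|/L'}. \tag{4.3}$$

*Proof.* Suppose $n$ is not $L'$-regular. Then $n\in\Sigma$, and there is a bounded $u$ with
$$Au=0\ \text{on }B(n,L'),\qquad M_{L'}u(n)=1,\qquad|u(n)|>\tfrac12 .$$
Let $\mathcal C\subset B(n,L^q)$ be the set of points that can be reached from $n$ inside $\Sigma$ by steps of length at most $L^3$. Let $\chi$ be the indicator of the closed $L^3/2$-neighbourhood of $\mathcal C$, and put $w=\chi u$. Then $\|w\|\ge\frac12$. Since $\chi Au=0$,
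$$\|Aw\|\le C\sum_{\chi(k)\ne\chi(m)}e^{-\rho|k-m|}|u(m)|.$$

In every term one of $k,m$ belongs to $B(n,L')$, so $|u(m)|\le e^{1+|k-m|/L'}$. The terms with $|k-m|>L^3/4$ therefore contribute at most $C(L')^de^{-\rho L^3/8}$.

In the other terms we have $L^3/4<\operatorname{dist}(m,\mathcal C)\le3L^3/4$. The ball $B(m,L^3/4)$ is then disjoint from $\Sigma$ and contained in $B(n,L'/2)$. By (4.2),
$$|u(m)|\le\sup_{r>L^3/4}e^{-r/L}e^{1+r/L'}\le e^{1-L^2/8}.$$
Altogether $\|Aw\|\le C(L')^de^{-L^2/8}\le e^{-L}\|w\|$, so $n$ is resonant.

If $\|A^{-1}\|<e^L$, no site is $(L',e^{-L})$-resonant, so all sites are $L'$-regular. Apply (4.2) at scale $L'$ to $u=A^{-1}e_n$, with $\Omega$ the complement of $B(n,L')$. This gives (4.3). ∎

### 4.3. The first scale

**Lemma 4.2.** *Let $L$ be an integer, large in terms of $q$, and put $T=L^{q+d}$. Assume that*
$$\|1_{B(n,L)^c}\,U^{-t}e_n\|\le T^{-4}\qquad\forall\, n\in\mathbb Z^d,\ 0\le t\le T. \tag{4.4}$$
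*If $1\le|z|\le1+1/T$, then every site is $L$-regular or $(L,L^{-q})$-resonant for $U-z$.*

*Proof.* Suppose $(U-z)u=0$ on $B(n,L)$, with $M_Lu(n)=1$ and $|u(n)|>\frac12$. Let $\chi$ be the indicator of $B(n,L)$ and define
$$a_0=e_n,\qquad a_{t+1}=\chi U^*a_t,\qquad r_t=(1-\chi)U^*a_t .$$
By induction $\|a_t-U^{-t}e_n\|\le tT^{-4}$, so $\|r_t\|\le T^{-3}$ for $t<T$. Using this bound on $B(n,2L)$ and (3.1) outside that ball, we get
$$|\langle u,r_t\rangle|\le CL^{d/2}T^{-3}+Ce^{-\rho L/2}\le T^{-2}.$$
Since $a_t$ is supported in $B(n,L)$, we have $\langle u,a_{t+1}\rangle=z\langle u,a_t\rangle-\langle u,r_t\rangle$. Hence the vector
$$w=\frac1T\sum_{0\le t<T}\bar z^{-t}a_t$$
satisfies $|\langle u,w\rangle-u(n)|\le1/T$. It is supported in $B(n,L)$, where $|u|\le e$, so $\|w\|\ge cL^{-d/2}$.

On the other hand, the sum defining $(U^*-\bar z)w$ telescopes, up to the terms $r_t$. Since $U$ is normal,
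$$\|(U-z)w\|=\|(U^*-\bar z)w\|\le4/T\le L^{-q}\|w\|.\qquad∎$$

### 4.4. Proof of Theorem B(i)

Let $U(\tau;W_0,V_0)$ be slow. Fix $C_0>\|W_0\|_\rho+\|V_0\|_\rho$, and let $q$ be given by Proposition 3.1. For a sufficiently large $L=L_0$, this operator satisfies (4.4) with $\frac12T^{-4}$ on the right. Since $U$ is norm continuous in $(W,V)$, condition (4.4) holds at scale $L_0$ in a neighbourhood of $(W_0,V_0)$.

Fix $(W,V)$ in this neighbourhood, and let $1\le|z|\le1+L_0^{-q-d}$. Consider the statement

$\mathcal P(L)$: every site is $L$-regular or $(L,L^{-q})$-resonant for $U-z$.

Lemma 4.2 gives $\mathcal P(L_0)$. By Proposition 3.1, $\mathcal P(L)$ implies the hypothesis of Lemma 4.1. That lemma then gives $\mathcal P(L'')$ for all $L''$ with $L^{q+1}\le L''\le e^{L/q}$. So $\mathcal P(L)$ holds for all $L\ge L_0^{q+1}$.

For large $t$, take $|z|=1+1/t$ and $L=2\log t$. Then $\|(U-z)^{-1}\|\le t<e^L$. Inserting (4.3) in Cauchy's formula for $U^t$, we obtain
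$$|U^t(m,n)|\le Ct\exp\Big(-\frac{c\,|m-n|}{(\log t)^{q+1}}\Big). \tag{4.5}$$

This implies that $U$ is slow. Indeed, put $a=1/(2q+2)$. If $|m-n|^a\le\log t$, then $|U^t(m,n)|\le1\le te^{-|m-n|^a}$. Otherwise (4.5) is at most $Cte^{-c|m-n|^{1/2}}$. Bounded times are covered by (3.1), and negative times by taking adjoints. ∎

## 5. From slow transport to localization

### 5.1. The excluded periods

We now prove Theorem B(ii). For $R=2^j$ put
$$\Lambda_1=\{|k|\le2R\},\qquad\Lambda_2=\{3R\le|k|\le9R\},\qquad\delta_R=R^{-\log R}.$$
Then $H_{\Lambda_1}\le4R^2+C_0$ and $H_{\Lambda_2}\ge9R^2-C_0$. For large $R$ we apply Lemma A.2 in the variable $\tau$. In each unit interval, the set of $\tau$ for which
$$\operatorname{dist}(\operatorname{spec}U_{\Lambda_1},\operatorname{spec}U_{\Lambda_2})\le\delta_R \tag{5.1}$$
is covered by $R^C$ intervals of length $\delta_R$. So the set of $\tau$ for which (5.1) holds for infinitely many $j$ has Hausdorff dimension zero.

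Fix $\tau$ outside this set, and assume that $U$ is slow with exponent $a\le1$.

### 5.2. A bound for all times

Let $R$ be large, $|n|\le R$ and $4R\le|m|\le8R$. Since $U$ is slow, the part of $U^se_n$ outside $B(n,R/2)$ has norm at most $C(1+|s|)e^{-cR^a}$. The same holds with $m$ in place of $n$. Duhamel's formula and (3.1) give, for all $t\in\mathbb Z$,
$$\|(U^t-U_{\Lambda_1}^t)e_n\|+\|(U^t-U_{\Lambda_2}^t)e_m\|\le Ct^2e^{-cR^a}.$$

Choose a real function $f$ on the unit circle, equal to $1$ on $\operatorname{spec}U_{\Lambda_1}$ and to $0$ on $\operatorname{spec}U_{\Lambda_2}$, with $\|f\|_{C^4}\le C\delta_R^{-4}$. Expanding $f$ in a Fourier series, we get
$$\|e_n-f(U)e_n\|+\|f(U)e_m\|\le C\delta_R^{-4}e^{-cR^a}.$$
Because $f(U)$ is self-adjoint and commutes with $U$, the left side bounds $|U^t(m,n)|$ for every $t$. Thus
$$\sup_t|U^t(m,n)|\le Ce^{-c|m|^a}\qquad\text{if }|m|\ge8|n|. \tag{5.2}$$

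Let $\Pi_j$ be the projection on $2^{j-1}\le|k|<2^j$, and $\Pi_0$ the projection on $k=0$. We always have $\|\Pi_iU^t\Pi_j\|\le1$. For $i\ge j+4$, estimate (5.2) improves this to $C_p2^{-pi}$ for every $p$. Schur's test, applied to $2^{s(i-j)}\|\Pi_iU^t\Pi_j\|$, now bounds $U^t$ on $H^s$ for $s>0$, uniformly in $t$.

In particular, the orbit of each $e_n$ is precompact in $\ell^2$, so $U$ has pure point spectrum. The projection of $e_n$ on the eigenspace of $\zeta$ is the limit of the averages of $\zeta^{-t}U^te_n$. It therefore satisfies the bound (5.2). These projections span a dense subspace of the eigenspace, and orthonormalization gives the required basis. ∎

## PART III. THE UNPERTURBED SYSTEMS

It remains to show that the systems (a) and (b) of Theorem A are slow.

## 6. Particles without kicks

We use the following form of the Granville–Spencer lemma [Bo05, Lemma 19.10]. For every large $D$ there is a partition of $\mathbb Z^d$ into sets of diameter at most $D^{C(d)}$ such that
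$$|n-n'|+\big||n|^2-|n'|^2\big|>D$$
whenever $n$ and $n'$ lie in different sets.

**Proposition 6.1.** *For every $\tau>0$ and $W\in\mathcal A_\rho$, the operator $U(\tau;W,0)$ is slow.*

*Proof.* Let $s=2\pi\tau t$ be large, let $\operatorname{Im}z=1/s$, and put $L=2\log s$. If $\big||n|^2-\operatorname{Re}z\big|>2C_0$, then the equation $(H-z)u(n)=0$ implies (4.1). So all sites which are not $L$-regular for $H-z$ satisfy $\big||n|^2-\operatorname{Re}z\big|\le2C_0$.

By the lemma above, with $D=L^3+4C_0$, these sites form an $(L,q)$-separated set for some $q=q(d)$. Hence (4.3) applies to $G=(H-z)^{-1}$.

With $G_0=(-\Delta-z)^{-1}$ we have
$$G=G_0-G_0(W-WGW)G_0,\qquad\int|G_0(m,m)G_0(n,n)|\,d\operatorname{Re}z\le\pi s .$$
For $m\ne n$ this gives
$$|U^t(m,n)|=\frac1{2\pi}\Big|\int_{\operatorname{Im}z=1/s}e^{-isz}G(m,n)\,dz\Big|\le Cs^2e^{-|m-n|/L^{q+1}} .$$
The left side is at most one, so it is also bounded by the square root of the right side. This is (4.5), and $U$ is slow. ∎

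## 7. One particle

In this section $d=1$, and $X$ is the diagonal matrix $Xe_n=ne_n$.

**Proposition 7.1.** *For every $\tau\in\mathcal D_1$ and $w,v\in\mathcal A_\rho$, the operator $U(\tau;w,v)$ is slow.*

We first show that the mean velocity vanishes. We then turn this into bounds for the numerator and the denominator in Cramer's rule.

### 7.1. Covariant families

For $\omega=(\beta,\theta)\in(\mathbb R/\mathbb Z)^2$ put
$$\mathcal U_\omega=\mathbf e(\tau X^2+\beta X+\theta)\,e^{-iv},\qquad\Phi(\beta,\theta)=(\beta+2\tau,\ \theta+\beta+\tau).$$
The skew shift $\Phi$ is uniquely ergodic [Fu]. The family $\mathcal U$ is *covariant*:
$$\mathcal U_\omega(m+1,n+1)=\mathcal U_{\Phi\omega}(m,n).$$

The bounded measurable covariant families form a finite von Neumann algebra, with
$$\operatorname{Tr}A=\int A_\omega(0,0)\,d\omega,\qquad\|A\|_2^2=\operatorname{Tr}A^*A .$$
Its Fuglede–Kadison determinant is
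$$\operatorname{Det}A=\inf_{\epsilon>0}\exp\big(\tfrac12\operatorname{Tr}\log(A^*A+\epsilon)\big).$$
It is multiplicative, also on non-invertible elements [FK]. By Jensen's inequality, $\operatorname{Det}A\le\|A\|_2$.

### 7.2. The velocity

Let $\chi=1(X\ge0)$, and let $\mathcal T_t=\chi\,\mathcal U_\omega^t\chi$ act on the range of $\chi$. We have $\mathcal T_t^*\mathcal T_t=1-A_t^*A_t$, where $A_t=(1-\chi)\mathcal U_\omega^t\chi$ is Hilbert–Schmidt. So $\det\mathcal T_t^*\mathcal T_t$ is an ordinary Fredholm determinant.

**Lemma 7.2.** *For all $t\ge1$,*
$$\int\log\det\mathcal T_t^*\mathcal T_t\,d\omega\ge-Ct .$$

*Proof.* Truncate $\mathcal U_\omega$ to $\Lambda=[-M,M]$ as in Section 3.1, and put $I=[0,M]$. By the Cauchy–Binet formula,
$$\det(\mathcal U_\Lambda^t)_{I,I}=\sum\prod_{j=1}^t\det(\mathcal U_\Lambda)_{I_{j-1},I_j}.$$
The sum is over subsets $I_j\subset\Lambda$ with $\#I$ elements, where $I_0=I_t=I$.

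This is a trigonometric polynomial in $\beta$. The frequency of a term is $\sum_{j<t}\sum_{n\in I_j}n$, which is maximal only when every $I_j$ equals $I$. Jensen's formula therefore gives
$$\int\log|\det(\mathcal U_\Lambda^t)_{I,I}|^2\,d\omega\ge t\log|\det(e^{-iv_\Lambda})_{I,I}|^2 .$$

By unitarity, $|\det(\mathcal U_\Lambda^t)_{I,I}|^2=\det(1-A^*A)$ with $A=(1-\chi)\mathcal U_\Lambda^t\chi$. By (3.1), $A\to A_t$ in Hilbert–Schmidt norm as $M\to\infty$. The integrands are non-positive, so Fatou's lemma yields
$$\int\log\det\mathcal T_t^*\mathcal T_t\,d\omega\ge t\log\det\mathcal T_1^*\mathcal T_1 .$$

The last determinant does not depend on $\omega$. It is positive because the Toeplitz operator $\chi e^{-iv}\chi$ is invertible. Indeed, split $v=v_-+v_+$ into its negative and non-negative Fourier modes. The operator is then the product of the Toeplitz operators of $e^{-iv_-}$ and $e^{-iv_+}$, whose inverses are those of $e^{iv_-}$ and $e^{iv_+}$. ∎

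**Lemma 7.3.** *As $t\to\infty$, $\ \int\|X\mathcal U_\omega^te_0\|^2d\omega=o(t^2)$.*

*Proof.* Since $\mathcal U^{-1}X\mathcal U=X-v'$, we have
$$\mathcal U^{-t}X\mathcal U^t=X+tJ_t,\qquad J_t=-\frac1t\sum_{0\le s<t}\mathcal U^{-s}v'\,\mathcal U^s .$$
By the mean ergodic theorem, $J_t$ converges in $\|\cdot\|_2$ to a bounded self-adjoint covariant family $J$, and $\operatorname{Tr}J=0$. The lemma asserts that $J=0$.

If $J\neq0$, then the projection $\Pi=1(J<-2b)$ is non-zero for some $b>0$. Along a subsequence of times, $J_t\to J$ strongly for almost every $\omega$. Then $X/t+J_t\to J$ in the strong resolvent sense. Take a bounded continuous $f$, equal to $0$ on $(-\infty,-2b]$ and to $1$ on $[-b,\infty)$. We get
$$\|1(X\ge-bt)\,\mathcal U^t\Pi e_0\|\le\|f(X/t+J_t)\Pi e_0\|\longrightarrow\|f(J)\Pi e_0\|=0 .$$
By covariance and dominated convergence, $\int\|\chi\,\mathcal U^t\Pi e_n\|^2d\omega\to0$ uniformly for $0\le n\le bt$. Also $\int\|(1-\chi)\Pi e_n\|^2d\omega\to0$ as $n\to+\infty$. So $Z=\chi\Pi\,1(0\le X\le bt)$ satisfies
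$$\int\|Z\|_{HS}^2\,d\omega=bt\operatorname{Tr}\Pi+o(t),\qquad\int\|\mathcal T_tZ\|_{HS}^2\,d\omega=o(t).$$

For $0<\epsilon<1$, let $N_\epsilon$ be the number of eigenvalues of $\mathcal T_t^*\mathcal T_t$ below $\epsilon$. Since $\|Z\|\le1$,
$$\|Z\|_{HS}^2\le N_\epsilon+\epsilon^{-1}\|\mathcal T_tZ\|_{HS}^2 .$$
Moreover $\log\det\mathcal T_t^*\mathcal T_t\le N_\epsilon\log\epsilon$. Along the subsequence we conclude that
$$\limsup\frac1t\int\log\det\mathcal T_t^*\mathcal T_t\,d\omega\le b\operatorname{Tr}\Pi\cdot\log\epsilon .$$
For small $\epsilon$ this contradicts Lemma 7.2. ∎

For real $\lambda$ with $|\lambda|\le\rho/2$, put $\mathcal U^{(\lambda)}=e^{\lambda X}\mathcal Ue^{-\lambda X}$. This conjugation replaces $v(x)$ by $v(x-i\lambda)$, so $\|\mathcal U^{(\lambda)}\|\le e^{C|\lambda|}$.

**Corollary 7.4.** *There is $\lambda\in(0,\rho/2)$ such that $\log\operatorname{Det}(1-\mathcal U^{(\pm\lambda)})<\lambda/16$.*

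*Proof.* Translation in $\theta$ preserves the trace and multiplies $\mathcal U^{(\pm\lambda)}$ by an arbitrary number of modulus one. So $\operatorname{Det}(\zeta-\mathcal U^{(\pm\lambda)})$ is the same for all $|\zeta|=1$. Taking the product over the $t$-th roots of unity, we get
$$\operatorname{Det}(1-\mathcal U^{(\pm\lambda)})^t=\operatorname{Det}\big(1-(\mathcal U^{(\pm\lambda)})^t\big)\le1+\|(\mathcal U^{(\pm\lambda)})^t\|_2 .$$

Take $\lambda=20/t$. Let $\xi_t$ be a random variable equal to $n/t$ with probability $\int|\mathcal U_\omega^t(n,0)|^2d\omega$. Then
$$\|(\mathcal U^{(\pm\lambda)})^t\|_2^2=\mathbb E\,e^{\pm40\xi_t}.$$
By Lemma 7.3, $\xi_t\to0$ in probability. Also $\mathbb E\,e^{\pm80\xi_t}\le\|\mathcal U^{(\pm2\lambda)}\|^{2t}\le C$. Hence the displayed expectation tends to one. For large $t$ we obtain
$$\log\operatorname{Det}(1-\mathcal U^{(\pm\lambda)})\le(\log3)/t<\lambda/16 .\qquad∎$$

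### 7.3. Proof of Proposition 7.1

We may assume $\hat w(0)=0$. Put $U=U(\tau;w,v)$ and $\Lambda=[n-L,n+L]$, with $L$ a large integer. All estimates below are uniform in $n$.

*1. The static potential.* The part of the matrix $w_\Lambda$ with $|k|=|k'|$ has bounded Hilbert–Schmidt norm. So has the matrix $S$ with entries $\hat w(k-k')/(k^2-k'^2)$ for $|k|\ne|k'|$, and zero otherwise. Lemma A.1, Duhamel's formula and (3.1) give
$$\|(U_\Lambda-\mathcal U_0)1_\Lambda\|_{HS}\le C. \tag{7.1}$$

*2. The denominator.* By (7.1) and covariance, for $t\ge1$,
$$\operatorname{tr}U_\Lambda^t=\sum_{k\in\Lambda}\mathbf e(t\tau k^2)\,g_t(2\tau k)+O(tL^{1/2}),\qquad g_t(\beta)=\mathcal U_{(\beta,0)}^t(0,0).$$
Since $\|X\mathcal U^se_0\|\le Cs$, we have $|g_t'|\le Ct^2$. Hence the Fourier coefficients of $g_t$ have $\ell^1$ norm at most $Ct^2$. Weyl's inequality and (1.2) give, uniformly in $\alpha$,
$$\Big|\sum_{k\in\Lambda}\mathbf e(t\tau k^2+\alpha k)\Big|\le Ct^CL^{1-c}.$$
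Thus $|\operatorname{tr}U_\Lambda^t|\le Ct^CL^{1-c}$. By the Erdős–Turán inequality, the eigenvalues of $U_\Lambda$ have discrepancy at most $CL^{-2a}$ on the unit circle, for some $a\in(0,\frac12)$.

Let $|z|=1+e^{-L^a}$. On the unit circle, the function $\zeta\mapsto\log|z-\zeta|$ has non-negative mean and variation $O(L^a)$. Koksma's inequality gives
$$\log|\det(z-U_\Lambda)|\ge-CL^{1-a}. \tag{7.2}$$
See [KN, Chapter 2] for these two inequalities.

*3. The numerator.* Let $\lambda$ be as in Corollary 7.4. Write $z/|z|=\mathbf e(-\theta)$ and put
$$A=1-\mathcal U^{(\pm\lambda)},\qquad F=e^{\pm\lambda X}(z-U_\Lambda)e^{\mp\lambda X}.$$
These matrices are bounded in $\|\cdot\|_{\rho/2}$. Moreover, $\mathbf e(\theta)F$ differs from the restriction of $A_{(0,\theta)}$ to $\Lambda$ by $o(L^{1/2})$ in Hilbert–Schmidt norm. To see this, use (7.1) within a large fixed distance of the diagonal, and exponential decay beyond that distance.

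So for every polynomial $p$, the number $(\#\Lambda)^{-1}\operatorname{tr}p(F^*F)$ differs by $o(1)$ from a Birkhoff average of the continuous function $\omega\mapsto p(A_\omega^*A_\omega)(0,0)$. By unique ergodicity it tends to $\operatorname{Tr}p(A^*A)$, uniformly in $n$ and $z$. By approximation, the same holds for $p(x)=\log(x+\epsilon)$.

For a small fixed $\epsilon$ and all large $L$, Corollary 7.4 now gives
$$\|\operatorname{adj}F\|\le\epsilon^{-1/2}\det(F^*F+\epsilon)^{1/2}\le e^{\lambda L/8}.$$
Using both signs, we get
$$|\operatorname{adj}(z-U_\Lambda)(m,n)|\le e^{-\lambda|m-n|+\lambda L/8}. \tag{7.3}$$

*4. Conclusion.* By (7.2) and (7.3), $|(z-U_\Lambda)^{-1}(m,n)|\le e^{-\lambda L/4}$ for $L/2\le|m-n|\le L$. Cauchy's formula gives $|U_\Lambda^t(m,n)|\le Ce^{-\lambda L/4}$ for these $m$ and for $0\le t\le e^{L^a}$. For the same times, Duhamel's formula and (3.1) then give
$$\|(U^t-U_\Lambda^t)e_n\|\le Cte^{-\lambda L/5}.$$
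Hence $|U^t(m,n)|\le Cte^{-L^a}$ when $|m-n|=L+1$. For $t>e^{L^a}$ this bound is trivial, and negative times follow by taking adjoints. So $U$ is slow. ∎

## 8. Proof of Theorem A

Let $\tau\in\mathcal D_d\subset\mathcal D_1$. In case (b), $U(\tau;W_0,V_0)$ is slow by Proposition 6.1. In case (a), it is the tensor product of the operators $U_j=U(\tau;w_j,v_j)$, and
$$|U^t(m,n)|\le\min_j|U_j^t(m_j,n_j)|.$$
So it is slow by Proposition 7.1. The first two assertions of Theorem A now follow from Theorem B.

For the last assertion, let $(W_k,V_k)\to(W_0,V_0)$, and let $G_k$ be the set of $\tau$ for which $U(\tau;W_k,V_k)$ is slow. This is an $F_\sigma$ set, because the entries of $U^t$ are continuous in $\tau$. Every $\tau\in\mathcal D_d$ belongs to $G_k$ for all large $k$. By dominated convergence, $\operatorname{Leb}(I\setminus G_k)\to0$ for every bounded interval $I\subset(0,\infty)$. By Theorem B(ii), the operator is localized for almost every $\tau\in G_k$. ∎

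## Appendix. Three lemmas

**Lemma A.1.** *Let $D,A,A'$ be finite Hermitian matrices with $\|A\|,\|A'\|\le C_0$, and let $[D,S]=A-A'$. Then*
$$\|\mathbf e(\tau(D+A))-\mathbf e(\tau(D+A'))\|\le C\|S\|.$$
*The same holds with the Hilbert–Schmidt norm on both sides.*

*Proof.* We have $(D+A)(1-S)-(1-S)(D+A')=SA'-AS$. By Duhamel's formula,
$$\mathbf e(\tau(D+A))(1-S)-(1-S)\,\mathbf e(\tau(D+A'))$$
is bounded by $C$ times the norm of $S$, in either norm. Removing the two terms containing $S$ gives the result. ∎

**Lemma A.2.** *For $j=1,2$ let $A_j(s)=\mathbf e(sX_j)K_j$, where $K_j$ is unitary and $X_j$ is Hermitian, of size and norm at most $\nu$. Assume that the spectra of $X_1$ and $X_2$ lie in two intervals at distance at least one. For $\delta<1$, the set of $s$ in a unit interval with*
$$\operatorname{dist}(\operatorname{spec}A_1(s),\operatorname{spec}A_2(s))\le\delta$$
*is covered by $C\nu^3$ intervals of length $\delta$.*

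*Proof.* By Rellich's theorem, the eigenvalues of $A_j(s)$ can be written $\mathbf e(\mu(s))$ with $\mu$ real analytic. We have $\mu'=\langle X_j\psi,\psi\rangle$ for a corresponding unit eigenvector $\psi$.

For each of the at most $\nu^2$ pairs of eigenvalues, $1\le|\mu_1'-\mu_2'|\le2\nu$. So $\mu_1-\mu_2$ is within $\delta/4$ of an integer only on $O(\nu)$ intervals of length at most $\delta/2$. Elsewhere $|\mathbf e(\mu_1)-\mathbf e(\mu_2)|>\delta$. ∎

**Lemma A.3.** *Let $f$ be a $C^1$ semi-algebraic function of degree at most $D$, $D\ge2$, on an open subset of $[0,1]^s$. Then, with $C=C(s)$:*

*(i) the set $\{|f|\le\epsilon,\ |\nabla f|\ge\eta\}$ has measure at most $D^C\epsilon/\eta$;*

*(ii) the image under $f$ of $Z=\{|\nabla f|\le\eta\}$ is covered by $D^C$ intervals of length $D^C\eta$.*

Part (ii) is a case of Yomdin's quantitative Sard theorem [YC].

*Proof.* (i) Cover the set by its parts where $|\partial_if|\ge\eta/\sqrt s$. A line in the $i$-th direction meets the $i$-th part in at most $D^C$ intervals, each of length at most $2\sqrt s\,\epsilon/\eta$.

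(ii) The set $f(Z)$ is a union of at most $D^C$ intervals or points. For $y\in f(Z)$, select $x(y)\in Z$ with $f(x(y))=y$, one coordinate at a time. At each stage take the midpoint of the first component of the set of admissible values.

This selection has degree at most $D^C$. After removing $D^C$ points, it is $C^1$ with monotone coordinates on each remaining interval. So $\int_{f(Z)}|x'|\le D^C$. Since $1=\nabla f\cdot x'\le\eta|x'|$, the measure of $f(Z)$ is at most $D^C\eta$. ∎

## References

[BPR] S. Basu, R. Pollack and M.-F. Roy, *Algorithms in Real Algebraic Geometry*, 2nd ed., Springer, 2006.

[Bo02] J. Bourgain, Estimates on Green's functions, localization and the quantum kicked rotor model, *Ann. of Math.* 156 (2002).

[Bo05] J. Bourgain, *Green's Function Estimates for Lattice Schrödinger Operators and Applications*, Ann. of Math. Studies 158, Princeton, 2005.

[BJ] J. Bourgain and S. Jitomirskaya, Absolutely continuous spectrum for 1D quasiperiodic operators, *Invent. Math.* 148 (2002).

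[BK] J. Bourgain and I. Kachkovskiy, Anderson localization for two interacting quasiperiodic particles, *Geom. Funct. Anal.* 29 (2019).

[CCFI] G. Casati, B. V. Chirikov, J. Ford and F. M. Izrailev, Stochastic behavior of a quantum pendulum under a periodic perturbation, *Lecture Notes in Physics* 93, Springer, 1979.

[DHLV] W. De Roeck, A. Hannani, A. Lerose and N. Vandenbosch, Stark localization of interacting particles, arXiv:2602.23352.

[EK] L. H. Eliasson and S. B. Kuksin, KAM for the nonlinear Schrödinger equation, *Ann. of Math.* 172 (2010).

[FGP] S. Fishman, D. R. Grempel and R. E. Prange, Chaos, quantum recurrences, and Anderson localization, *Phys. Rev. Lett.* 49 (1982).

[FS] J. Fröhlich and T. Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, *Comm. Math. Phys.* 88 (1983).

[FK] B. Fuglede and R. V. Kadison, Determinant theory in finite factors, *Ann. of Math.* 55 (1952).

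[Fu] H. Furstenberg, Strict ergodicity and transformation of the torus, *Amer. J. Math.* 83 (1961).

[GK] F. Germinet and A. Klein, A characterization of the Anderson metal-insulator transport transition, *Duke Math. J.* 124 (2004).

[G+] Y. Guo et al., Observation of many-body dynamical localization, arXiv:2312.13880.

[He] M. Herman, Une méthode pour minorer les exposants de Lyapounov et quelques exemples montrant le caractère local d'un théorème d'Arnold et de Moser sur le tore de dimension 2, *Comment. Math. Helv.* 58 (1983).

[KN] L. Kuipers and H. Niederreiter, *Uniform Distribution of Sequences*, Wiley, 1974.

[Ma] K. Mahler, Zur Approximation der Exponentialfunktion und des Logarithmus I, II, *J. Reine Angew. Math.* 166 (1932).

[N+] S. Notarnicola, F. Iemini, D. Rossini, R. Fazio, A. Silva and A. Russomanno, From localization to anomalous diffusion in the dynamics of coupled kicked rotors, arXiv:1709.05657.

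[QAPF] P. Qin, A. Andreanov, H. C. Park and S. Flach, Interacting ultracold atomic kicked rotors: loss of dynamical localization, *Sci. Rep.* 7 (2017), 41139.

[RRGK] C. Rylands, E. B. Rozenbaum, V. Galitski and R. Konik, Many-body dynamical localization in a kicked Lieb–Liniger gas, *Phys. Rev. Lett.* 124 (2020).

[SW] Y. Shi and L. Wen, All coupling Anderson localization in the quantum kicked rotor model, arXiv:2611.18320.

[SY] J. Shi and X. Yuan, Anderson localization for the quantum kicked rotor model, arXiv:1909.13763.

[YC] Y. Yomdin and G. Comte, *Tame Geometry with Application in Smooth Analysis*, Lecture Notes in Math. 1834, Springer, 2004.
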